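\documentclass[a4paper, 12pt]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\scal}{\boldsymbol{s}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{Global rigidity for the constant scalar curvature equation and Riemannian submersions with Einstein fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the canonical variation of a Riemannian submersion with totally geodesic, positive Einstein fibers over a base of dimension at least two. Once the fibers are small, we show that every constant scalar curvature metric in the conformal class has a conformal factor which is constant along the fibers. Otoba and Petean had proved this near the trivial solution. The main step is a symmetry theorem on products of Einstein manifolds, obtained from a two-point maximum principle. It also answers a question of Akutagawa, Florit and Petean in the Einstein case, and proves Petean's uniqueness conjecture for product metrics on $S^2\times S^2$.
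\end{abstract}

\section{Introduction}
The solution of the Yamabe problem (cf.~\cite{LP}) provides one metric of constant scalar curvature in each conformal class on a closed manifold, but the set of all such metrics is rarely known in the positive case. Shrinking the fibers of a product or of a Riemannian submersion produces many of them by bifurcation (de Lima--Piccione--Zedda \cite{dLPZ}, Bettiol--Piccione \cite{BP}). For totally geodesic fibers $(F,\hat g)$ with $\lambda_1(-\Delta_{\hat g})>\scal_{\hat g}/(m-1)>0$, where $m$ is the total dimension and $\scal$ denotes scalar curvature, Otoba--Petean \cite[Theorem 1.1]{OP} showed that, when the fibers are small, the conformal factors \emph{sufficiently close to a bifurcation point} are constant along the fibers.

In this article, we remove the closeness assumption for Einstein fibers. All manifolds are connected. Let $(F^k,t\hat g)\to(M^m,g(t))\xrightarrow{\varphi}(N^n,h)$ be the canonical variation of a Riemannian submersion of closed manifolds with totally geodesic fibers, and suppose each $g(t)$ has constant scalar curvature. Put $a_m=\frac{4(m-1)}{m-2}$ and $p_m=\frac{2m}{m-2}$.

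\begin{theorem}\label{thm:main}
If $\hat g$ is Einstein, $\scal_{\hat g}>0$ and $n\ge2$, then there exists $\varepsilon>0$ with the following property. For every $t\in(0,\varepsilon)$ and every constant scalar curvature metric $e^{2f}g(t)$, the function $f$ is constant along the fibers of $\varphi$. Thus, up to scaling, these metrics are exactly the metrics $(\varphi^*v)^{p_m-2}g(t)$, where $v>0$ solves the subcritical equation
\[
-a_m\Delta_hv+\scal_{g(t)}(v-v^{p_m-1})=0\quad\text{on }N.
\]
\end{theorem}

The theorem covers the Yamabe minimizers and the whole of each bifurcating branch over $(0,\varepsilon)$. The Einstein condition implies the spectral hypothesis of \cite{OP}, and the theorem is false under that hypothesis alone (Remark \ref{rem:sharp}). We deduce it from a result on products in which nothing is assumed to be small.

\begin{theorem}\label{thm:product}
Let $n,k\ge2$, $m=n+k$, and let $(F^k,\hat g)$ be closed with $\Ric_{\hat g}=(k-1)\hat g$. Let $(N^n,h)$ be either Euclidean space, or closed with $\Ric_h=\rho h$ and $-(n-1)<\rho<k-1$. If $u>0$ is bounded on $N\times F$ and $u^{p_m-2}(h+\hat g)$ has constant positive scalar curvature, then $u$ is constant along $F$.
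\end{theorem}

We write $Y$ for the Yamabe constant, and $Y_N$ for the infimum of the Yamabe quotient of $N\times F$ over functions on $N$.

\begin{corollary}\label{cor:yamabe}
Let $n,k$ and $(F,\hat g)$ be as in Theorem \ref{thm:product}.
\begin{enumerate}
\item $Y(\R^n\times F)=Y_{\R^n}(\R^n\times F)$.
\item If $(N^n,h)$ is closed, $\Ric_h=\rho h$ and $\frac{n-1}{n}(k-1)\le\rho<k-1$, then $h+\hat g$ is, up to scaling, the only constant scalar curvature metric in its conformal class.
\end{enumerate}
\end{corollary}

Akutagawa--Florit--Petean \cite{AFP} asked whether (1) holds for Yamabe metrics $\hat g$, and expressed its right hand side by a Gagliardo--Nirenberg constant. Their numerical value now gives $Y(\R^2\times S^2)\approx59.405$, which by \cite[Theorem 1.1]{AFP} bounds the Yamabe invariant of $S^2\times S^2$ from below. Statement (2) applies to $g_{S^2}+\delta g_{S^2}$ for $1/2\le\delta<1$, as conjectured by Petean \cite{P}. The question whether all solutions on products of spheres depend on one factor is discussed by Petean--Barrantes \cite{PB}.

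Symmetry was known on the conformally flat cylinder $\R\times S^k$ (Caffarelli--Gidas--Spruck \cite{CGS}, Schoen \cite{S}); see Dolbeault--Esteban--Loss \cite{DEL} for subcritical equations on cylinders. For $n\ge2$, the closest results we know are the linear stability of the ground state on $\R^n\times S^k$, verified numerically in low dimensions by Petean--Ruiz \cite{PR2}, the lower bounds for Yamabe constants in \cite{PR1}, \cite{RV}, and the existence of axially symmetric minimizers (Sung \cite{Su}). Our argument follows the scheme of the moving plane method, with reflections replaced by a two-point maximum principle of the kind used by Kendall \cite{K} and Andrews--Clutterbuck \cite{AC}. The modulus of continuity is the distance function of a filling of $N\times F$ modeled on a Poincar\'e--Einstein metric. For a different use of such metrics in the Yamabe problem, see \cite{L}, \cite{MWYZ}.

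Fillings are defined in Sect.~\ref{sect:setup}, and the maximum principle (Proposition \ref{prop:max}) is proved in Sect.~\ref{sect:max}. In Sect.~\ref{sect:existence}, we construct the fillings by a shooting argument. Sect.~\ref{sect:product} contains the proofs of Theorem \ref{thm:product} and Corollary \ref{cor:yamabe}, and Sect.~\ref{sect:canonical} that of Theorem \ref{thm:main}.

\section{A setup for fillings of Riemannian products}\label{sect:setup}
Until the end of Sect.~\ref{sect:product}, $N$ and $F$ are as in Theorem \ref{thm:product}, with $\rho=0$ if $N=\R^n$, and $(X,g)=(N\times F,h+\hat g)$. Set
\[
\sigma=\frac{n\rho+k(k-1)}{m-1},\quad
\nu_-=\frac{k-1-\rho}{m-2},\quad \mu=\frac{k-\rho}{m-1},\quad \nu_+=\frac{k+1-\rho}{m}.
\]
The assumption on $\rho$ gives $0<\nu_-<\mu<\nu_+<1$. The metric $e^{-2\ell}g$ has constant scalar curvature $(m-1)c$ if and only if
\begin{equation}\label{eq:ell}
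2\Delta_g\ell=(m-2)|d\ell|^2-\sigma+ce^{-2\ell}.
\end{equation}
We call $\ell$ a \emph{tame solution} if it solves \eqref{eq:ell} for some $c\ge0$ and both $|d\ell|$ and $ce^{-2\ell}$ are bounded. For $u$ as in Theorem \ref{thm:product}, $e^{-2\ell}=u^{p_m-2}$ defines a tame solution, by the Harnack inequality and interior gradient estimates. When $N=\R^n$, any sequence of translates of a tame solution, normalized by additive constants to vanish at a fixed point, subconverges in $C^\infty_{\rm loc}$ to a tame solution, possibly with another $c$. We call the limit a \emph{limit translate}.

\begin{definition}
A \emph{filling} is a triple $(\alpha,\beta,\lambda)$ of smooth functions of $r\in[0,T]$, even at $r=0$, such that $\alpha>0$ on $[0,T]$, $\beta>0$ on $(0,T]$, $\lambda>0$ on $[0,T)$, and
\[
\beta=r^2+O(r^4),\qquad\lambda(T)=0,\qquad\alpha'(T)>0,\qquad\beta'(T)>0.
\]
\end{definition}

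Let $Z$ be the completion of $(0,T]\times X$ for the metric $\bar g=dr^2+\alpha h+\beta\hat g$. We identify its strictly convex boundary $\{r=T\}$ with $X$, and denote by $\omega$ the restriction to $X$ of the distance of $Z$. Put
\begin{gather*}
p=\frac{\alpha'}{2\alpha},\quad q=\frac{\beta'}{2\beta},\quad H=np+kq,\quad\nu=\alpha-\beta,\\
\gamma_1=\alpha+\lambda,\quad\gamma_2=\beta+\lambda,\quad\kappa_i=\frac{(\gamma_i')^2}{4\gamma_i},\\
e_1=\sigma-\rho-(k-1)\nu,\qquad e_2=\sigma-(k-1)+(n-1)\nu.
\end{gather*}
Note that $e_1=(k-1)(\mu-\nu)$ and $e_2-e_1=(m-2)(\nu-\nu_-)$. The eigenvalues of $\Ric_{\bar g}+m\bar g$ on $\partial_r$, $TN$, $TF$ are
\begin{gather*}
R_0=m-n(p'+p^2)-k(q'+q^2),\\
R_1=m+\frac\rho\alpha-p'-Hp,\qquad R_2=m+\frac{k-1}\beta-q'-Hq.
\end{gather*}
Finally, let $E_1=\alpha p^2-\beta-e_1-\kappa_1$ and $E_2=\beta q^2-\alpha-e_2-\kappa_2$.

\begin{definition}
A filling is \emph{admissible} if the functions
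\[
Q_0=\lambda R_0+nE_1+kE_2,\qquad Q_1=\lambda R_1+E_1,\qquad Q_2=\lambda R_2+E_2
\]
are positive on $(0,T)$.
\end{definition}

The model is the limiting case $\rho=-(n-1)$, $\alpha=\cosh^2r$, $\beta=\sinh^2r$, $\lambda=\beta(T)-\beta$, where all $Q_i$ vanish. For $X=\mathbb H^n\times S^k$ this $Z$ is a tube in hyperbolic space.

\begin{lemma}\label{lem:geodesic}
Any two distinct points $x_\pm\in X$ are joined by a shortest geodesic which lies in the smooth part of $Z$ and meets the boundary only at its ends, transversally.
\end{lemma}
\begin{proof}
If $F$ is the unit sphere, then $Z$ is smooth and this follows from strict convexity. Otherwise $F$ has diameter less than $\pi$ by Cheng's theorem. Let $Z_0$ be the product of $\R$ and a disc, with the smooth metric $dr^2+\alpha\,dz^2+\beta\,d\vartheta^2$. Taking for $z$ and $\vartheta$ the distances from $x_-$ in $N$ and in $F$ defines a $1$-Lipschitz map $Z\to Z_0$. Join the images of $x_\pm$ by a shortest geodesic of $Z_0$. Along it, $\alpha\dot z$ and $\beta\dot\vartheta$ are constant. If it met the axis, then $\beta\dot\vartheta=0$, so $\vartheta(x_+)=0$ because $\vartheta(x_+)<\pi$. Folding it onto $\{\vartheta=0\}$ would then give a shortest curve with a corner. Hence it misses the axis, and it lifts, along shortest geodesics of $N$ and $F$, to a curve of the same length from $x_-$ to $x_+$.
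\end{proof}

\section{A two-point maximum principle}\label{sect:max}
Fix a filling and distinct points $x_\pm\in X$, and write $\omega=\omega(x_-,x_+)$. Parametrize the geodesic of Lemma \ref{lem:geodesic} from $x_-$ to $x_+$ by arclength $s\in[-\omega/2,\omega/2]$. Its velocity is $v=\dot r\partial_r+v_1+v_2$ with $v_1\in TN$, $v_2\in TF$, and $\xi^2:=\alpha|v_1|^2+\beta|v_2|^2$ is constant in $s$. Norms of vectors refer to $\bar g$. Set
\[
I=\int_{-\omega/2}^{\omega/2}e^{2s}\left(Q_0\dot r^2+Q_1|v_1|^2+Q_2|v_2|^2\right)ds.
\]

\begin{lemma}\label{lem:second}
There exist $g$-orthonormal bases $\{f_i^\pm\}_{i=1}^m$ of $T_{x_\pm}X$ and smooth functions $L_i$ near $0$ such that $L_i(0)=\omega$,
\[
L_i(\epsilon)\ge\omega\left(\exp^g_{x_-}(\epsilon e^{-\omega/2}f_i^-),\ \exp^g_{x_+}(\epsilon e^{\omega/2}f_i^+)\right),
\]
and
\begin{equation}\label{eq:second}
\sum_iL_i''(0)\le\left((m-2)\xi^2-\sigma\right)\sinh\omega-I.
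\end{equation}
Moreover, $\sum_iL_i'(0)^2\ge c_0$ if $\omega\le c_0$, where $c_0>0$ does not depend on $x_\pm$.
\end{lemma}
\begin{proof}
Let $\Pi_1,\Pi_2$ be the projections onto $TN,TF$, let $G=\lambda\,\mathrm{Id}+\alpha\Pi_1+\beta\Pi_2$, and let $G^\perp$ be the compression of $G$ to $v^\perp$. It is positive definite, at the ends by transversality. Let $K$ be the symmetric endomorphism of $v^\perp$ with $KG^\perp+G^\perp K=\nabla_vG^\perp$, extended by $Kv=0$. Solving $\nabla_vV_i=KV_i$, we obtain $m$ fields $V_i\perp v$ with $\sum V_i\otimes V_i=G^\perp$.

We first estimate $\mathcal C:=\sum|\nabla_vV_i|^2=\tr(KGK)=\frac12\tr(K\nabla_vG)$. With $a\odot b=a\otimes b+b\otimes a$, we have
\[
\nabla_vG=\frac{\lambda'}2\,v\odot\partial_r+\sum_{j=1,2}\gamma_j'\Big(\dot r\,\Pi_j-\frac12v_j\odot\partial_r\Big).
\]
Let $\{b_{1l}\}$, $\{b_{2l}\}$ be $\bar g$-orthonormal bases of $TN$, $TF$. Then
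\[
2\mathcal C=\sum_{j,l}\gamma_j'\big\langle Kb_{jl},\ \dot r\,b_{jl}-\langle v,b_{jl}\rangle\partial_r\big\rangle,\qquad\sum_{j,l}\gamma_j|Kb_{jl}|^2\le\mathcal C,
\]
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cost}
\mathcal C\le(n\kappa_1+k\kappa_2)\dot r^2+\kappa_1|v_1|^2+\kappa_2|v_2|^2.
\end{equation}

Choose functions $\zeta_i(s)$ such that $f_i^\pm:=(V_i+\zeta_iv)(\pm\omega/2)$ is tangent to $X$. On the boundary, $G$ is the contravariant tensor $g^{-1}$, so $\{f_i^\pm\}$ are $g$-orthonormal bases. Let $L_i(\epsilon)$ be the length of a variation with field $e^s(V_i+\zeta_iv)$ whose ends move along the $g$-geodesics in the statement. The varied curves stay in $Z$ by transversality.

Put $\psi=n\alpha+k\beta$, $\mathcal T=\tr G^\perp=m\lambda+\psi-\xi^2$, and $\mathcal R=\sum\langle R(V_i,v)v,V_i\rangle$. The second variation formula, followed by integration by parts using $\lambda(T)=0$, yields
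\begin{align*}
\sum L_i''(0)&=\int e^{2s}\big(\mathcal T+\dot{\mathcal T}+\mathcal C-\mathcal R\big)ds-\tfrac12\big[e^{2s}\dot\psi\big]_{-\omega/2}^{\omega/2}\\
&=\int e^{2s}\big(\psi-m\lambda-\xi^2+\mathcal C-\tfrac12\ddot\psi-\mathcal R\big)ds.
\end{align*}
By the curvature formulas for warped products,
\[
\tfrac12\ddot\psi+\mathcal R=\lambda\Ric_{\bar g}(v,v)+(n\alpha p^2+k\beta q^2)\dot r^2+(\rho+\alpha p^2)|v_1|^2+(k-1+\beta q^2)|v_2|^2.
\]
Together with \eqref{eq:cost}, $|v|=1$ and $\int e^{2s}ds=\sinh\omega$, this gives \eqref{eq:second}.

Suppose finally that $\omega\to0$ and $L_i'(0)=[e^s\zeta_i]_{-\omega/2}^{\omega/2}\to0$ for all $i$ along a sequence of pairs. Identify tangent spaces by parallel transport along the geodesics. Since $\mathcal C$ is bounded, $f_i^+-f_i^-\to0$, so the two frames $(f_1^\pm,\dots,f_m^\pm,\partial_r)$ eventually have the same orientation. But both frames $(f_1^\pm,\dots,f_m^\pm,v)$ are oriented like $(V_1,\dots,V_m,v)$, and $\dot r$ has opposite signs at the two ends. This is a contradiction.
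\end{proof}

Let $\Lip_\omega\ell$ denote the Lipschitz constant of $\ell$ with respect to $\omega$.

\begin{proposition}\label{prop:max}
Let the filling be admissible, and let $\ell$ be a tame solution. Suppose there are $\omega_1>0$ and $b<1$ such that $\ell(x_+)-\ell(x_-)\le b\,\omega$ whenever $\omega\ge\omega_1$. If $\Lip_\omega\ell\le1$, then $\Lip_\omega\ell<1$.
\end{proposition}
\begin{proof}
Let $\phi(\omega)=\omega-\delta(\omega+\omega^2)$. It suffices to show that $\ell(x_+)-\ell(x_-)-\phi(\omega)\le0$ on $\{\omega\le\omega_1\}$ for some $\delta>0$. Suppose this fails for a small $\delta$. After passing to a limit translate if $N=\R^n$, the left hand side attains a positive maximum, at a pair with $0<\omega<\omega_1$. At this pair, the first variation formula gives $|d\ell|_g^2(x_\pm)=\phi'^2\xi^2$, and Lemma \ref{lem:second} gives
\[
e^{\omega}\Delta_g\ell(x_+)-e^{-\omega}\Delta_g\ell(x_-)\le\phi'\sum L_i''(0)-2\delta\sum L_i'(0)^2.
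\]
Since $\ell(x_+)-\ell(x_-)\le\omega$, we have $e^{\omega-2\ell(x_+)}\ge e^{-\omega-2\ell(x_-)}$. By \eqref{eq:ell}, the left hand side is therefore at least $((m-2)\phi'^2\xi^2-\sigma)\sinh\omega$. Hence \eqref{eq:second} implies
\begin{equation}\label{eq:hopf}
\phi'I+2\delta\sum L_i'(0)^2\le(1-\phi')\left((m-2)\phi'\xi^2+\sigma\right)\sinh\omega\le C\delta\omega,
\end{equation}
with $C$ independent of $\delta$. As $I\ge0$, the last assertion of Lemma \ref{lem:second} bounds $\omega$ away from zero independently of $\delta$. Now $\ddot r=p|v_1|^2+q|v_2|^2$, and $p,q>0$ near $T$. So the geodesic must cross a slab $T-2r_0\le r\le T-r_0$, with a small $r_0>0$ independent of $\delta$. By admissibility, $I$ is bounded away from zero. This contradicts \eqref{eq:hopf} for small $\delta$.
\end{proof}

\section{Existence of admissible fillings}\label{sect:existence}

\begin{proposition}\label{prop:fillings}
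For any $0<\lambda_-<\lambda_+$, there is a family of admissible fillings, with connected parameter space, which contains members with $\lambda(0)=\lambda_-$ and with $\lambda(0)=\lambda_+$, and along which $\omega$ is continuous in the bi-Lipschitz sense. Every member satisfies $\beta'\ge0$, $\nu'\le0$, and
\begin{equation}\label{eq:bounds}
\nu_-\le\nu\le\nu_+,\quad\lambda(0)\le\beta(T)\le C\lambda(0),\quad\beta'\le C(\beta+|\nu'|)\ \text{ where }\beta\ge1,
\end{equation}
with $C=C(n,k,\rho)$.
\end{proposition}

The fillings will solve a system of ODEs for $(\beta,\nu,\lambda,J)$, where $J=-\nu'/2$. Regard $\alpha=\beta+\nu$, $\gamma_i$ and $e_i$ as functions of these variables, and define
\begin{gather*}
\eta=n\beta+k\alpha,\quad\eta_1=\eta-\beta,\quad\eta_2=\eta-\alpha,\quad D=k\gamma_1\eta_2+n\gamma_2\eta_1,\\
w=\frac{nk(m-1)}D,\quad\tau_1=\frac{k\gamma_1\eta_2}D,\quad\tau_2=1-\tau_1,\quad\theta=\frac{k\alpha((k-1)\gamma_1+n\gamma_2)}D.
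\end{gather*}
We write $D_0,w_0,\theta_0$ for the values of $D,w,\theta$ at $\lambda=0$. Then
\begin{equation}\label{eq:D}
\begin{gathered}
D=D_0+(m-1)\eta\lambda,\qquad D_0=\eta_1\eta_2+(m-1)\alpha\beta,\\
1-\theta=n\beta(k\gamma_1+(n-1)\gamma_2)/D.
\end{gathered}
\end{equation}
Define $W$ by
\begin{equation}\label{eq:W}
D_0W=n\eta_1e_1+k\eta_2e_2=k(k-1)(1-\nu)\alpha+n(\rho+(n-1)\nu)\beta.
\end{equation}
Since $\rho+(n-1)\nu_-=(k-1)(\rho+n-1)/(m-2)>0$, we have $W>0$ for $\nu$ in a neighborhood of $[\nu_-,\nu_+]$ in $(0,1)$, to which we restrict $\nu$. Next, define $P_0,p,q,U,\kappa_i,B$ as functions of $(\beta,\nu,\lambda,J)$ by
\begin{gather*}
P_0=\sqrt{\alpha\beta(1+W)+\alpha^2\beta^2(w_0-w)J^2/D_0},\\
\alpha p=P_0-\theta_0J,\qquad\beta q=\alpha p+J,\qquad U=\alpha p+\tau_1J,\\
\kappa_i=\tau_i^2J^2/\gamma_i,\qquad B=2(\beta q^2-\alpha p^2)-m\nu+k-1-\rho.
\end{gather*}
The system is
\begin{equation}\label{eq:ode}
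\begin{gathered}
\beta'=2\beta q,\qquad\nu'=-2J,\qquad\lambda'=-2U,\\
(\lambda J)'=\alpha e_1-\beta e_2+\lambda(B-HJ+\kappa_2-\kappa_1).
\end{gathered}
\end{equation}
It implies $\alpha'=2\alpha p$, $\gamma_1'=-2\tau_1J$ and $\gamma_2'=2\tau_2J$. Hence $p,q,\kappa_i$ agree with the quantities of Sect.~\ref{sect:setup}.

\begin{lemma}\label{lem:positive}
Along a solution of \eqref{eq:ode}, $Q_0,Q_1,Q_2$ are positive wherever $\beta,\lambda,J$ are positive.
\end{lemma}
\begin{proof}
The definitions give
\begin{align*}
J'+HJ&=\alpha R_1-\beta R_2+B,\\
\beta E_2-\alpha E_1&=2UJ+\lambda(\kappa_2-\kappa_1)+\alpha e_1-\beta e_2,\\
B&=E_2-E_1+\kappa_2-\kappa_1+\beta q^2-\alpha p^2-\nu.
\end{align*}
By the first two identities, the last equation of \eqref{eq:ode} says that $\alpha Q_1=\beta Q_2$. We write $Q_1=\beta\chi$ and $Q_2=\alpha\chi$. The first and third then yield
\begin{equation}\label{eq:J}
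\lambda(J'+HJ)=\gamma_2E_2-\gamma_1E_1+\lambda(\kappa_2-\kappa_1+\beta q^2-\alpha p^2-\nu).
\end{equation}

Let $\mathcal H=R_0-nR_1-kR_2$. From \eqref{eq:W},
\begin{equation}\label{eq:1+W}
D_0(1+W)=m(m-1)\alpha\beta+n\rho\beta+k(k-1)\alpha,
\end{equation}
so $\mathcal H=H^2-np^2-kq^2-D_0(1+W)/(\alpha\beta)$. The quadratic part can be written in two ways:
\[
H^2-np^2-kq^2=\frac{D_0(\alpha p+\theta_0J)^2}{\alpha^2\beta^2}-w_0J^2=\frac{n\eta_1\alpha p^2+k\eta_2\beta q^2-nkJ^2}{\alpha\beta}.
\]
The first expression and the definition of $P_0$ give $\mathcal H=-wJ^2$. The second, together with $n\eta_1\kappa_1+k\eta_2\kappa_2=nk\eta_1\eta_2J^2/D$ and \eqref{eq:D}, gives
\begin{equation}\label{eq:E}
n\eta_1E_1+k\eta_2E_2=\alpha\beta\mathcal H+nkJ^2\Big(1-\frac{\eta_1\eta_2}D\Big)=\lambda\eta wJ^2.
\end{equation}

Put $H_1=H-p$ and $H_2=H-q$. Differentiating $\mathcal H$ gives the contracted Bianchi identity $\frac12\mathcal H'+H\mathcal H+nH_1R_1+kH_2R_2=0$. Hence
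\begin{equation}\label{eq:bianchi}
nH_1R_1+kH_2R_2=wJ\Big(J'+HJ-\frac{JD'}{2D}\Big).
\end{equation}
With $P=\alpha p+\theta J$, we compute
\begin{gather*}
\frac{JD'}{2D}=\kappa_2-\kappa_1+J(\theta p+(1-\theta)q),\\
\beta q^2-\alpha p^2-J(\theta p+(1-\theta)q)=(q-p)P.
\end{gather*}
Substituting these and \eqref{eq:J} into \eqref{eq:bianchi}, we obtain
\begin{equation}\label{eq:sum}
\begin{split}
nH_1Q_1+kH_2Q_2={}&(nH_1-wJ\gamma_1)E_1+(kH_2+wJ\gamma_2)E_2\\
&+\lambda wJ\big((q-p)P-\nu\big).
\end{split}
\end{equation}
Now $H_1\eta_2-H_2\eta_1=(m-1)J$ and $n\gamma_2H_1+k\gamma_1H_2=DP/(\alpha\beta)$. It follows that the coefficients of $E_1$ and $E_2$ in \eqref{eq:sum} are $n\eta_1P/(\alpha\beta)$ and $k\eta_2P/(\alpha\beta)$. Likewise $n\beta H_1+k\alpha H_2=D_0P_0/(\alpha\beta)$. By \eqref{eq:E}, equation \eqref{eq:sum} becomes
\begin{equation}\label{eq:key}
D_0P_0\,\chi=\lambda wJ\Big(\eta PJ+\alpha\beta\big((q-p)P-\nu\big)\Big).
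\end{equation}

Since $\nu>0$, we have $\eta\eta_2\le D_0\le\eta\eta_1<\eta^2$. Therefore
\[
\theta=k\alpha\,\frac{\eta_2+(m-1)\lambda}{D_0+(m-1)\eta\lambda}\ge\theta_0,\qquad P\ge P_0\ge\sqrt{\alpha\beta}.
\]
Also $\alpha\beta(q-p)=\nu P+((1-\theta)\alpha+\theta\beta)J\ge\nu P$, so $(q-p)P\ge\nu$. Thus \eqref{eq:key} gives $\chi\ge\lambda\eta wJ^2/D_0>0$. Finally, $Q_0=\eta\chi+\lambda\mathcal H\ge\lambda wJ^2(\eta^2/D_0-1)>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fillings}]
\emph{Step 1: solutions starting at $\beta=0$.}
Write $J=\sqrt\beta\,y$. At $\beta=0$ we have $\nu(1+W)=1$ and $\theta_0=1$. So $\alpha p$, $\beta q$, $U$ are $\sqrt\beta$ times analytic functions of $(\beta,\nu,\lambda,y)$, and $\beta q=\sqrt\beta(1+O(\beta))$. With $\beta$ as the independent variable, $d\nu/d\beta$ and $d\lambda/d\beta$ are analytic in $(\beta,\nu,\lambda,y)$, and
\[
2\beta\frac{dy}{d\beta}=\frac{\nu e_1}\lambda+m(\nu_+-\nu)-(k+1)y+O(\beta)
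\]
with an analytic remainder. This is a Briot--Bouquet system whose exponents $0,0,-(k+1)/2$ are not positive integers. Hence, for each $(\nu_0,\lambda_0)$ in the rectangle $\mathcal P=[\nu_-,\nu_+]\times[\lambda_-,\lambda_+]$, it has a unique analytic solution with $\nu(0)=\nu_0$, $\lambda(0)=\lambda_0$ and
\begin{equation}\label{eq:y0}
(k+1)y(0)=(k-1)\nu_0(\mu-\nu_0)/\lambda_0+m(\nu_+-\nu_0),
\end{equation}
and this solution depends continuously on $(\nu_0,\lambda_0)$. In the variable $r$, the functions $\alpha,\beta,\lambda$ are even and $\beta=r^2+O(r^4)$. We extend the solution maximally in $\{\lambda>0\}$.

\emph{Step 2: estimates.}
Consider an initial interval on which $J\ge0$ and $\nu\ge\nu_-$. There $\int J\,dr\le1/2$. Since $\eta_1\le2\eta_2$ and $\gamma_1\ge\nu_-$, we have $0\le\tau_2\le C\gamma_2$, and so
\begin{equation}\label{eq:gamma}
\lambda_0\le\beta+\lambda\le C\lambda_0.
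\end{equation}
Also $(\sqrt\beta)'\ge\sqrt{\nu_-}$, so the interval has bounded length. Where $\beta\ge1$, we have $P_0\le C(\beta+J)$ and hence $\beta'\le C(\beta+J)$. So far $C$ depends only on $n,k,\rho$.

From now on constants may depend on $\mathcal P$. Away from $r=0$ we have $|(\lambda J)'|\le C(1+J)(1+\lambda J)$, so $\lambda J$ is bounded by Gronwall's inequality. Thus the solution continues as long as $\lambda$ stays away from $0$. For small $\lambda$, \eqref{eq:gamma} bounds $\beta$ from below, $P_0\ge C^{-1}(1+\sqrt\lambda J)$, and $|U-P_0|\le C\lambda J$. Hence there is $c_1>0$ such that, for small $\lambda$,
\begin{equation}\label{eq:end}
\lambda'\le-c_1,\qquad\lambda J'\ge c_1J-C-C\lambda J^2.
\end{equation}
Choose first $J_1$ large and then $\delta$ small. Then \eqref{eq:end} holds for $\lambda\le\delta$, and the solution cannot leave $\Omega=\{\lambda<\delta,\ J>J_1\}$ while $\nu\ge\nu_-$.

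\emph{Step 3: shooting.}
Let $\mathcal A\subset\mathcal P$ consist of the parameters for which there is $r_1\ge0$ with $y(r_1)<0$ and $\nu>\nu_-$ on $[0,r_1]$. Let $\mathcal B$ consist of those for which there is $r_1$ such that $y>0$ on $[0,r_1]$ and, at $r_1$, either $\nu<\nu_-$ or the solution lies in $\Omega$. These sets are open in $\mathcal P$, and disjoint by Step 2. By \eqref{eq:y0}, $\mathcal A$ contains the side $\nu_0=\nu_+$ and $\mathcal B$ contains the side $\nu_0=\nu_-$. A closed set separating two opposite sides of a rectangle contains a connected set meeting the other two. So there is a connected set $\mathcal S\subset\mathcal P\setminus(\mathcal A\cup\mathcal B)$ meeting both sides $\lambda_0=\lambda_\pm$.

We claim that $y>0$ throughout for parameters in $\mathcal S$. Otherwise, let $r_1\ge0$ be the first point with $y(r_1)\le0$. As the parameter is in neither $\mathcal A$ nor $\mathcal B$, we have $y(r_1)=0$ and $\nu(r_1)\ge\nu_-$. Near $r_1$, the last equation of \eqref{eq:ode} has the form
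\begin{equation}\label{eq:Gamma}
2\beta\frac{dy}{d\beta}=a\Gamma+by,\qquad\Gamma=\nu e_1-(m-2)(\nu-\nu_-)\gamma_2+2\lambda\nu W,
\end{equation}
where $a>0$ and $b$ are smooth, and $b=-(k+1)$ at $\beta=0$. Indeed, $\Gamma$ is the value of $(\lambda J)'$ at $J=0$. It follows that $\Gamma(r_1)\le0$, with equality if $r_1=0$. Since $\Gamma>0$ when $\nu=\nu_-$, we get $\nu(r_1)>\nu_-$.

At $r_1$ the derivatives of $\nu$ and $\gamma_2$ vanish, so $d\Gamma/d\beta=2\nu(\lambda\,\partial_\beta W-W)$, where $\partial_\beta$ is taken at fixed $\nu$. Since $D_0W$ is positive and affine in $\beta$ and $D_0$ is convex in $\beta$, the function $D_0^2\,\partial_\beta W$ decreases in $\beta$. Its value at $\beta=0$ is
\[
k(k-1)(m-1)\nu^2\big(n(\nu-\mu)-k(1-\nu)\big).
\]
This is negative, because $\nu\le\nu_+$ means $(m-1)(\nu-\mu)\le1-\nu$. Thus $d\Gamma/d\beta<0$ at $r_1$, and \eqref{eq:Gamma} shows that $y<0$ just after $r_1$. The parameter then lies in $\mathcal A$, a contradiction.

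Consequently, for parameters in $\mathcal S$, we have $J>0$ for $r>0$, $\nu\ge\nu_-$, and $J\le J_1$ where $\lambda<\delta$. By Step 2, $\lambda$ tends to $0$ at a finite $r=T$, and \eqref{eq:bounds} holds.

\emph{Step 4: the boundary.}
Near $T$, use $\lambda$ as the independent variable. At $\lambda=0$ the function $U=\sqrt{\alpha\beta(1+W)}$ does not depend on $J$. Therefore
\[
\frac{d(\lambda J)}{d\lambda}=\mathcal G:=\mathcal G_0(\beta,\nu)+\lambda\,\mathcal G_1(\beta,\nu,\lambda,J)
\]
with smooth $\mathcal G_0,\mathcal G_1$. Since $J$ is bounded, $J(\lambda)=\int_0^1\mathcal G(s\lambda)\,ds$ is continuous up to $\lambda=0$. If $J$ is $C^j$ up to $\lambda=0$, then $\beta,\nu$ are $C^{j+1}$ and $\lambda\,dJ/d\lambda=\mathcal G-J$ is $C^j$, so $\mathcal G$ and $J$ are $C^{j+1}$. Hence the solution is smooth on $[0,T]$.

Clearly $\beta'(T)>0$. At $T$ we have $2UJ=\beta e_2-\alpha e_1$, and hence
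\[
U\alpha'=2U^2-\theta_0(\beta e_2-\alpha e_1).
\]
If $\nu(T)\le\mu$, then $e_1\ge0$ and \eqref{eq:W} gives $U^2>\theta_0\beta e_2$, so $\alpha'(T)>0$. Suppose $\nu(T)>\mu$. By \eqref{eq:1+W}, $D_0(1+W)=k\eta_2+(m-1)\beta(m\alpha-n\mu)>k\eta_2$, so $U^2>\theta_0\beta$. From $y(0)>0$, $\nu_0\ge\nu(T)$ and $\lambda_0\le\beta(T)$ we get, at $T$,
\[
-\nu e_1\le(k-1)\nu_0(\nu_0-\mu)<m(\nu_+-\nu)\beta.
\]
Therefore $\beta e_2-\alpha e_1=(m-2)(\nu-\nu_-)\beta-\nu e_1<2(1-\nu)\beta$, and again $\alpha'(T)>0$.

Each parameter in $\mathcal S$ thus gives a filling, which is admissible by Lemma \ref{lem:positive}. Where $\lambda<\delta$, we have $\lambda'\le-c_1$ and uniform bounds on $\alpha',\beta'$. Hence $T$, and the positive functions $\alpha(Ts)$ and $\beta(Ts)/s^2$ in $C^0([0,1])$, depend continuously on the parameter in $\mathcal S$. This gives the continuity of $\omega$.
\end{proof}

\section{Products of Einstein manifolds}\label{sect:product}
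The following statement contains Theorem \ref{thm:product}.

\begin{theorem}\label{thm:tame}
Every tame solution on $N\times F$ is constant along $F$.
\end{theorem}
\begin{proof}
Let $\ell$ be tame, and let $\Lambda\ge1$ be a bound for $|d\ell|$. We first find $b<1$ and $d_1>0$ such that, for every filling satisfying \eqref{eq:bounds},
\begin{equation}\label{eq:far}
\ell(x_+)-\ell(x_-)\le b\,\omega(x_-,x_+)\quad\text{if }d_g(x_-,x_+)\ge d_1.
\end{equation}
For closed $N$, take $d_1$ larger than the diameter of $X$. For $N=\R^n$, write $z$ for the Euclidean coordinate. Since $\sigma/(m-2)=\mu\nu_-<\nu_-$, we may fix $b_1>0$ with $\sigma/(m-2)<b_1^2<\nu_-$. The function $e^{-(m-2)\ell/2}$ is a positive supersolution of $-\Delta_g+(m-2)\sigma/4$, while $e^{-(m-2)b_1|z-z_-|/2}$ is a subsolution for large $|z-z_-|$ and tends to zero. The maximum principle and the gradient bound give $\ell(x_+)-\ell(x_-)\le b_1|z_+-z_-|+C$. As $\omega\ge\sqrt{\nu_-}\,|z_+-z_-|$, this proves \eqref{eq:far}.

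Next, $\Lip_\omega\ell\le1$ for the fillings of Proposition \ref{prop:fillings} with $\lambda(0)$ large. Indeed, by \eqref{eq:bounds} and $\int|\nu'|\,dr\le1$, the width of the collar $\{\beta\ge\Lambda^2\}$ tends to infinity with $\lambda(0)$, so we may assume it exceeds $\Lambda d_1$. If $d_g(x_-,x_+)\le d_1$, every curve in $Z$ from $x_-$ to $x_+$ then has length at least $\Lambda d_g(x_-,x_+)$, whether or not it leaves the collar. The remaining pairs are covered by \eqref{eq:far}.

Apply Proposition \ref{prop:fillings} with such a large $\lambda_+$ and any $\lambda_-<\lambda_+$. Along the family, $\Lip_\omega\ell$ is continuous, and it is at most $1$ for some member. It never equals $1$, by Proposition \ref{prop:max} and \eqref{eq:far}. By connectedness it is less than $1$ for all members. Taking a member with $\lambda(0)=\lambda_-$, we see that the oscillation of $\ell$ on each fiber is at most $\pi\sqrt{\beta(T)}\le C\sqrt{\lambda_-}$. Now let $\lambda_-\to0$.
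\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:yamabe}]
(1) By \cite[Theorem 1.1]{AFP}, for any closed $(N^n,h)$ and any closed $(F,\hat g)$ of positive scalar curvature,
\begin{equation}\label{eq:AFP}
\begin{aligned}
\lim_{t\to0}Y(N\times F,h+t\hat g)&=Y(\R^n\times F),\\
\lim_{t\to0}Y_N(N\times F,h+t\hat g)&=Y_{\R^n}(\R^n\times F).
\end{aligned}
\end{equation}
Take a flat torus for $N$. Theorem \ref{thm:product}, applied to a Yamabe minimizer of $h/t+\hat g$, gives $Y=Y_N$ for every $t$.

(2) By Theorem \ref{thm:product}, a suitably scaled conformal factor solves $-\Delta_hu+\Lambda u=u^{p_m-1}$ on $N$, where $(p_m-2)\Lambda=\sigma$. The exponent is subcritical on $N$. By Bidaut-V\'eron--V\'eron \cite[Theorem 6.1]{BV}, positive solutions of such an equation are constant if $\Ric_h\ge\rho h$ and $0<(p_m-2)\Lambda\le n\rho/(n-1)$. The last inequality is equivalent to $\rho\ge\frac{n-1}n(k-1)$.
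\end{proof}

\section{The canonical variation of a Riemannian submersion with Einstein fibers}\label{sect:canonical}
We return to the setting of Theorem \ref{thm:main}, normalize $\Ric_{\hat g}=(k-1)\hat g$, and put $g_t=g(t)/t$. Horizontal lifts of radial geodesics trivialize $\varphi$ over small balls of $N$, isometrically on each fiber. In these trivializations, for any $t_j\to0$ and $x_j\in M$, the pointed manifolds $(M,g_{t_j},x_j)$ subconverge smoothly to $\R^n\times F$. In particular $\scal_{g_t}\to k(k-1)$. For small $t$, every constant scalar curvature metric conformal to $g_t$ is therefore a multiple of $u^{p_m-2}g_t$, where $u>0$ solves
\begin{equation}\label{eq:csc}
-a_m\Delta_{g_t}u+\scal_{g_t}(u-u^{p_m-1})=0.
\end{equation}
To pass from Theorem \ref{thm:tame} to $M$, we need a linearized version of it and an a priori bound. From now on $\rho=0$, so $\mu=k/(m-1)$ and $\sigma=(k-1)\mu=k-n\mu$.

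\begin{lemma}\label{lem:linear}
Let $\ell$ be a tame solution on $\R^n\times F$. If $\zeta$ is bounded, has mean zero on each fiber, and solves $\Delta\zeta=(m-2)\langle d\ell,d\zeta\rangle-ce^{-2\ell}\zeta$, then $\zeta=0$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:tame}, $\ell$ is a function on $\R^n$. On $\R^n$, put
\[
\Theta=e^{-\ell}\nabla^2e^\ell-\mu\,\mathrm{Id},\qquad\Psi=e^{2\ell}(\mu-|d\ell|^2),\qquad\mathcal L=\Delta-m\nabla\ell\cdot\nabla.
\]
The tensor $\Theta$ cannot vanish identically. Otherwise $\mu\,\partial_je^\ell=\partial_i\partial_i\partial_je^\ell=0$ for $i\ne j$, so $\ell$ would be constant and $\Theta=-\mu\,\mathrm{Id}$. We have $\nabla\Psi=-2e^{2\ell}\Theta\nabla\ell$, and \eqref{eq:ell} gives $\operatorname{div}\Theta=(m-1)\Theta\nabla\ell-(\tr\Theta)\nabla\ell$. Hence
\begin{equation}\label{eq:Psi}
\mathcal L\Psi+2(\tr\Theta)\Psi=-2e^{2\ell}|\Theta|^2.
\end{equation}

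We claim $\sup|d\ell|^2<\mu$. We may assume that the supremum is positive and, passing to a limit translate, attained. At a maximum point $\nabla^2\ell\,\nabla\ell=0$, and Bochner's formula gives
\[
(\Delta\ell)^2/(n-1)\le|\nabla^2\ell|^2\le ce^{-2\ell}|d\ell|^2.
\]
With $a=(m-2)|d\ell|^2-\sigma$ and $b=ce^{-2\ell}\ge0$, this says $(a+b)^2\le4(n-1)b|d\ell|^2$. Hence $a\le(n-1)|d\ell|^2$, that is, $|d\ell|^2\le\mu$. If equality held, the strong maximum principle applied to \eqref{eq:Psi} would give $\Psi\equiv0$ and $\Theta\equiv0$. This proves the claim.

Thus $\psi=\sqrt\Psi$ is comparable to $e^\ell$, and $(\mathcal L+\tr\Theta)\psi\le-e^{2\ell}|\Theta|^2/\psi$. Let $\zeta_1$ be the coefficient of $\zeta$ with respect to an eigenfunction of $-\Delta_{\hat g}$ with eigenvalue $\hat\lambda>0$. By the Lichnerowicz estimate, $\hat\lambda\ge k$. The function $f=e^\ell\zeta_1$ on $\R^n$ satisfies $(\mathcal L+\tr\Theta)f=(\hat\lambda-k)f$. If $f\not\equiv0$, we may assume $S=\sup f/\psi\in(0,\infty)$. Passing to limits of translates of both $\ell$ and $\zeta_1$, we may also assume that $S$ is attained. Then $S\psi-f\ge0$ has a zero, and
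\[
(\mathcal L+\tr\Theta-\hat\lambda+k)(S\psi-f)\le-Se^{2\ell}|\Theta|^2/\psi.
\]
The strong maximum principle gives $\Theta\equiv0$, which is impossible. So all coefficients of $\zeta$ vanish.
\end{proof}

The a priori bound follows from three known results. In (a) and (b), $g_j\to g_\infty$ smoothly on a ball in $\R^m$, the metrics $u_j^{p_m-2}g_j$ have a fixed positive constant scalar curvature, and $u_j(0)=\max u_j\to\infty$.
\begin{enumerate}
\item[(a)] If $m\ge6$, the Weyl tensor of $g_\infty$ vanishes at $0$. If $m\le5$, then $u_j(0)u_j(x)\le C|x|^{2-m}$ on a fixed smaller ball (Li--Zhang \cite[Theorem 2.1]{LZ}).
\item[(b)] Let $m\in\{4,5\}$ and $u_j(x)\le C|x|^{(2-m)/2}$. Then $u_j(0)u_j$ subconverges on a punctured neighborhood of $0$ to a solution of the conformal Laplace equation of $g_\infty$. Its expansion in conformal normal coordinates is $a|x|^{2-m}+A+o(1)$, with $a>0$ and $A\le0$ (Marques \cite[Sects.~4, 6]{M}; see also \cite{KMS}).
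\item[(c)] Let $m\in\{4,5\}$ and $n,k\ge2$. The minimal positive Green function of the conformal Laplacian of $\R^n\times F$ has positive mass, that is, the constant term of its expansion is positive (\cite[proof of Theorem 1.3]{AFP}).
\end{enumerate}

\begin{lemma}\label{lem:bound}
The positive solutions of \eqref{eq:csc} are bounded above uniformly for small $t$.
\end{lemma}
\begin{proof}
Otherwise there are $t_j\to0$ and solutions with $u_j(x_j)=\max u_j\to\infty$. After multiplying $u_j$ by constants tending to $1$, we may apply (a) and (b) around $x_j$. The limit metric is that of $\R^n\times F$. Its Weyl tensor vanishes nowhere, since its sectional value on planes tangent to $\R^n$ is $\sigma/(m-2)$. So $m\in\{4,5\}$ by (a). The estimate in (a) then verifies the hypothesis of (b). Let $u_\infty$ be the limit in (b), and let $G$ be the Green function in (c), scaled to have the same leading singularity. The functions $u_j(x_j)u_j$ are positive supersolutions of the conformal Laplacian on all of $M$. Comparing them, outside small balls about $x_j$, with the Dirichlet Green functions of large domains, we obtain $u_\infty\ge G$ near the pole. Hence $A>0$ by (c), contradicting (b).
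\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose there are $t_j\to0$ and positive solutions $u_j$ of \eqref{eq:csc} which are not constant along the fibers. Write $u_j^{p_m-2}=e^{-2\ell_j}$. Then $\ell_j$ solves \eqref{eq:ell} for the metric $g_{t_j}$, with both $\sigma$ and $c$ replaced by $\sigma_j=\scal_{g_{t_j}}/(m-1)\to\sigma$. By Lemma \ref{lem:bound}, the Harnack inequality and elliptic estimates, $e^{-2\ell_j}$ and the derivatives of $\ell_j$ of each positive order are uniformly bounded.

Let a bar denote the average over the fibers. Averaging commutes with the Laplacian, since the Laplacian is self-adjoint and preserves the functions constant along the fibers. Hence $\zeta_j=\ell_j-\bar\ell_j\not\equiv0$ satisfies $2\Delta\zeta_j=\Phi_j-\bar\Phi_j$, where
\[
\Phi_j=(m-2)\langle d\ell_j+d\bar\ell_j,d\zeta_j\rangle+\sigma_j\big(e^{-2\ell_j}-e^{-2\bar\ell_j}\big).
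\]
As $|\Phi_j|\le C\|\zeta_j\|_{C^1}$, local elliptic estimates and interpolation give $\|\zeta_j\|_{C^{1,1/2}}\le C\|\zeta_j\|_{C^0}$, with $C$ independent of $j$.

Choose as base points $x_j$ maximum points of $|\zeta_j|$. Along a subsequence, $\ell_j-\ell_j(x_j)$ converges to a tame solution $\ell$ on $\R^n\times F$, with $c=\lim\sigma_je^{-2\ell_j(x_j)}$. By Theorem \ref{thm:tame}, $\bar\ell_j-\ell_j(x_j)$ has the same limit. Therefore $\zeta_j/\|\zeta_j\|_{C^0}$ subconverges in $C^1_{\rm loc}$ to a bounded function $\zeta\not\equiv0$ with mean zero on each fiber, and
\[
\Phi_j/\|\zeta_j\|_{C^0}\to2(m-2)\langle d\ell,d\zeta\rangle-2ce^{-2\ell}\zeta.
\]
This limit has mean zero on each fiber. So $\zeta$ solves the equation of Lemma \ref{lem:linear}, which is a contradiction. The description by the equation on $N$ follows from $\Delta_{g(t)}\circ\varphi^*=\varphi^*\circ\Delta_h$.
\end{proof}

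\begin{remark}\label{rem:sharp}
The Einstein condition cannot be replaced by the spectral hypothesis of \cite{OP}. Let $\scal_{\hat g}$ be a positive constant, and suppose
\[
\frac{\scal_{\hat g}}{m-1}<\lambda_1(-\Delta_{\hat g})<\frac mk\cdot\frac{\scal_{\hat g}}{m-1}.
\]
This holds for $S^{k-1}\times S^1$, $k\ge3$, with a circle of suitable length. Let $u_0$ be the Gagliardo--Nirenberg ground state realizing $Y_{\R^n}(\R^n\times F)$ (cf.~\cite{AFP}), scaled to solve $-a_m\Delta u_0+\scal_{\hat g}(u_0-u_0^{p_m-1})=0$. The Pohozaev identity gives $k\int u_0^{p_m}=m\int u_0^2$. For a first eigenfunction $\phi_1$ of $F$, the second variation of the Yamabe quotient at $u_0$ in the direction $u_0\phi_1$ is then a positive multiple of $\lambda_1(-\Delta_{\hat g})-m\scal_{\hat g}/(k(m-1))<0$. Hence $Y(\R^n\times F)<Y_{\R^n}(\R^n\times F)$. By \eqref{eq:AFP}, for small $t$ no Yamabe minimizer of $(N\times F,h+t\hat g)$ is constant along $F$.
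\end{remark}

It remains open to characterize the fibers for which the conclusion of Theorem \ref{thm:main} holds. In particular, we do not settle the question of \cite{AFP} for Yamabe metrics that are not Einstein, and our argument does not cover one-dimensional bases.

\end{document}
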